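\documentclass[reqno,10pt]{article}
\usepackage{a4wide,amsmath,amsthm,amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{{\rm X}}
\newcommand{\D}{{\rm D}}
\newcommand{\sfd}{{\sf d}}
\renewcommand{\d}{{\mathrm d}}
\newcommand{\HH}{\mathcal H}
\newcommand{\lip}{{\rm lip}_a}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\id}{{\rm id}}
\newcommand{\len}{{\rm len}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fr}{\penalty-20\null\hfill\(\blacksquare\)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Nash embeddings and vector calculus\\ in finite Hausdorff dimension}
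\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact subset of Hilbert space with vanishing $(n+1)$-dimensional Hausdorff measure embeds in $\R^{2n+1}$ so that the length of every curve is preserved. The target dimension is optimal. We then characterise, by means of Sobolev spaces, the compact length spaces of finite Hausdorff dimension that have such an embedding. They include those with curvature bounded above or below.
\end{abstract}

\section{Introduction}
Every metric measure space carries Sobolev spaces and an abstract first-order calculus \cite{Che,AGS14,Gig18}. On a reflexive Banach space with an arbitrary measure, Pasqualetto and Rajala \cite{PR} made this calculus concrete: the tangent module consists of the sections of a bundle of linear subspaces, spanned by velocities of curves. One would like to know how far this description reaches. Which metric spaces can be placed in a Euclidean space without changing their Sobolev calculus, whatever the measure?

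Sobolev functions only see lengths of curves, so the question leads to Nash's embedding theorem \cite{Nash}. An $n$-dimensional Riemannian manifold has a length-preserving embedding in $\R^{2n+1}$, and by Gromov \cite{Gro} it has a length-preserving map to $\R^n$. These theorems were extended to polyhedra \cite{Krat,Ako,Min1}, to sub-Riemannian manifolds \cite{Pet,LD}, and to inverse limits of $n$-dimensional Euclidean polyhedra \cite{Pet,Min2}. In each case an approximation by $n$-dimensional manifolds or polyhedra is part of the data. Le Donne \cite{LD} asked what survives, allowing bounded distortion of lengths, if only the Hausdorff dimension is controlled. The bi-Lipschitz analogue is the problem of Lang and Plaut \cite{LP}, and it has a negative answer even for compact doubling subsets of Hilbert space \cite{OAI}.

We show that for lengths the answer is positive for all compact subsets of Hilbert space, with the dimensions of Nash and Gromov. There are three main results.
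\begin{itemize}
\item Theorem \ref{thm:red} is the principal one. If $K\subseteq\ell_2$ is compact and $\HH^{n+1}(K)=0$, then a typical $1$-Lipschitz map $K\to\R^n$ preserves all lengths, and a typical $1$-Lipschitz map $K\to\R^{2n+1}$ is a length-preserving embedding. No doubling, rectifiability or curvature is assumed.
\item In Theorem \ref{thm:char} we prove that a compact length space with $\HH^{n+1}(\X)=0$ has a length-preserving embedding in $\R^{2n+1}$ if and only if, for every measure, $W^{1,2}$ is a Hilbert space and vector-valued Lipschitz maps are dense in energy.
\item Theorem \ref{thm:curv} verifies this criterion under an upper or a lower curvature bound. The Hilbertianity of $W^{1,2}$ in these two cases is due to \cite{DGPS,NPS}.
\end{itemize}

The key step is Proposition \ref{prop:flat}: a compact $\HH^{n+1}$-null set can be pushed into an $n$-dimensional polyhedron by a map close to the identity and with Lipschitz constant close to $1$. The Federer--Fleming projection \cite{FF} gives no such control of the constant. Bate's perturbations \cite{Bate} control the constant and lower the dimension of purely unrectifiable sets, but do not produce polyhedra. Our construction combines a semi-discrete transport problem \cite{AHA} with a volume count in the spirit of the Alexandrov--Bakelman--Pucci estimate. The use of Baire's theorem follows \cite{KSS,LD}. Theorem \ref{thm:char} uses Nash's twist, and Theorem \ref{thm:curv} uses a variant of the strainers of Alexandrov geometry.

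\subsection*{List of symbols}
\begin{center}
\begin{tabular}{p{2cm} p{11.5cm}}
$\len(\gamma)$ & length of a curve, possibly infinite.\\
$\Sh(\X;E)$ & $1$-Lipschitz maps $\X\to E$, with the uniform distance.\\
$\sfd_p$ & the distance function $\sfd(\cdot,p)$.\\
$\lip\varphi$ & asymptotic slope, $\lip\varphi(x)=\inf_{r>0}\Lip(\varphi|_{B(x,r)})$.\\
$|\D_\mu f|$ & minimal weak upper gradient; for vector-valued maps see Definition \ref{def:vd}.\\
$T_\nu E$ & tangent bundle of a weighted Hilbert space $(E,\nu)$, as in \cite{PR}.\\
$\Gamma_b$, $Q_b$ & a pair of dual quadratic forms; see \eqref{eq:Q}.
\end{tabular}
\end{center}

\section{Preliminaries}
Throughout, $n\geq1$ is an integer, $(\X,\sfd)$ is a compact metric space, and measures are finite, non-negative and Borel. The letter $E$ stands for $\R^N$ or $\ell_2$. We identify $\R^M$ with the span of the first $M$ coordinates of $\ell_2$.

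\subsection{Classical notions on lengths and polyhedra}
\subsubsection*{Length-preserving maps}
A \textbf{curve} is a continuous map defined on $[0,1]$, and \textbf{short} means $1$-Lipschitz. A continuous map $F\colon\X\to E$ is \textbf{length-preserving} if $\len(F\circ\gamma)=\len(\gamma)$ for all curves $\gamma$, rectifiable or not. If $\X$ is a length space, such a map is short. A short map is length-preserving as soon as
\begin{equation}\label{eq:lp}
\len(F\circ\gamma)\geq\sfd(\gamma_0,\gamma_1)\quad\text{for every curve }\gamma,
\end{equation}
as one sees by applying \eqref{eq:lp} to subcurves. The space $\Sh(\X;E)$ is complete. By compactness, for every $\eps>0$ the following subset is open:
\[
\mathcal I_\eps\coloneqq\{G\in\Sh(\X;E)\;|\;G(x)\neq G(y)\text{ whenever }\sfd(x,y)\geq\eps\}.
\]
The next lemma makes lower bounds for lengths stable under perturbations.

\begin{lemma}\label{lem:stable}
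Let $A_1,\dots,A_m$ be closed sets covering $\X$. Let $F,\psi$ be maps from $\X$ to normed spaces with $|F(x)-F(y)|\geq|\psi(x)-\psi(y)|$ whenever $x,y$ lie in a common $A_i$. Then for every continuous $G$ and every curve $\gamma$ we have
\[
\len(G\circ\gamma)\geq|\psi(\gamma_1)-\psi(\gamma_0)|-2m\|G-F\|_\infty.
\]
\end{lemma}
\begin{proof}
Set $t_0=0$. If $t_j<1$, some $A_i$ contains $\gamma_t$ for a sequence of times $t\downarrow t_j$, and so it contains $\gamma_{t_j}$. Let $t_{j+1}>t_j$ be the last time at which $\gamma$ is in $A_i$. No set is used twice, thus we reach $1$ in at most $m$ steps. Now sum the increments of $G\circ\gamma$ over this partition.
\end{proof}

\subsubsection*{Polyhedra}
A \textbf{polyhedron} is a finite union of compact simplices in $\R^M$. A continuous map on $\R^M$ is \textbf{piecewise linear} (PL) if it is affine on each member of a finite cover by convex sets defined by finitely many linear inequalities. PL maps are stable under composition, and they send polyhedra to polyhedra without raising the dimension. We use the following theorem of Krat and Akopyan \cite{Krat,Ako}; see also \cite{Pet,Min1}.

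\begin{theorem}[Folding of polyhedra]\label{thm:KA}
Let $P$ be a polyhedron of dimension at most $n$ and let $N\geq n$. Every short map $P\to\R^N$ is a uniform limit of maps that are affine and isometric on each simplex of some triangulation of $P$.
\end{theorem}

\subsection{Sobolev calculus}
\subsubsection*{Metric Sobolev spaces}
Let $p,q\in(1,\infty)$ be conjugate and let $\mu$ be a measure on a complete separable metric space. A \textbf{$q$-test plan} is a probability $\pi$ on absolutely continuous curves with $\iint|\dot\gamma_t|^q\,\d t\,\d\pi<\infty$, whose time marginals are bounded by a fixed multiple of $\mu$. A function $f\in L^p(\mu)$ belongs to $W^{1,p}$ if some non-negative $G\in L^p(\mu)$ satisfies
\[
\int|f(\gamma_1)-f(\gamma_0)|\,\d\pi\leq\iint G(\gamma_t)|\dot\gamma_t|\,\d t\,\d\pi
\]
for all $q$-test plans. The least such $G$ is $|\D_\mu f|$. Unless stated otherwise, $p=2$. We need four known facts.
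\begin{itemize}
\item[(S1)] For $f\in W^{1,2}(\X,\mu)$ there are Lipschitz $f_k$ with $f_k\to f$ and $\lip f_k\to|\D_\mu f|$ in $L^2(\mu)$ \cite{AGS13}.
\item[(S2)] If $W^{1,2}(\X,\mu)$ is Hilbert, then $\langle\nabla f,\nabla g\rangle\coloneqq\frac14(|\D_\mu(f+g)|^2-|\D_\mu(f-g)|^2)$ is bilinear $\mu$-a.e.\ \cite{Gig15}. If this holds for every $\mu$, then $\X$ is called \textbf{universally infinitesimally Hilbertian}.
\item[(S3)] For Lipschitz $f$ there is a $2$-plan $\eta$ such that, for $\mu$-a.e.\ $x$ with $|\D_\mu f|(x)>0$, the number $|\D_\mu f|(x)$ is the essential supremum of $|(f\circ\gamma)'_t|/|\dot\gamma_t|$ for the measure $|\dot\gamma_t|\,\d t\,\d\eta$ conditioned on $\gamma_t=x$ \cite[Theorem 1.1]{EBS}. Here a $2$-plan is a measure on curves whose length-weighted barycenter has a density in $L^2(\mu)$. For any such plan and any Lipschitz $g$, we have $|(g\circ\gamma)'_t|\leq|\D_\mu g|(\gamma_t)|\dot\gamma_t|$ a.e.
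\item[(S4)] The space $W^{1,2}(E,\nu)$ is Hilbert. Each of its elements $f$ has a gradient $\nabla_\nu f$, which is a section of $T_\nu E$, is linear in $f$, and satisfies $|\nabla_\nu f|=|\D_\nu f|$. There are Lipschitz $f_k\in C^1(E)$ with $f_k\to f$ and $|\nabla f_k|\to|\D_\nu f|$ in $L^2(\nu)$. See \cite[Sections 2 and 3]{PR}.
\end{itemize}
In (S4) we even have $\nabla f_k\to\nabla_\nu f$ in $L^2(\nu;E)$. Indeed, a weak limit of $\nabla f_k$ has norm at most $|\D_\nu f|$, and by integration by parts its projection on $T_\nu E$ is $\nabla_\nu f$. Hence it equals $\nabla_\nu f$, and the norms converge.

\begin{lemma}\label{lem:transfer}
Let $\iota\colon\X\to E$ be a length-preserving embedding and let $\nu=\iota_\#\mu$. Then for every $p\in(1,\infty)$ the map $f\mapsto f\circ\iota$ is a bijection $W^{1,p}(E,\nu)\to W^{1,p}(\X,\mu)$, and $|\D_\mu(f\circ\iota)|=|\D_\nu f|\circ\iota$.
\end{lemma}
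\begin{proof}
A test plan of $(E,\nu)$ is concentrated on curves in the closed set $\iota(\X)$. These have the form $\iota\circ\gamma$ with $\gamma$ continuous. The two curves have the same length on every interval, so one is absolutely continuous if and only if the other is, with the same speed. Thus $\iota$ identifies the test plans of the two spaces.
\end{proof}

\subsubsection*{Vector-valued maps}
\begin{definition}[Vector density]\label{def:vd}
Let $\varphi\colon\X\to\R^m$ be Lipschitz. We let $|\D_\mu\varphi|$ be the supremum of $|\D_\mu(\xi\cdot\varphi)|$ over a countable dense set of unit vectors $\xi$. We call $G\in L^2(\mu)$ \textbf{admissible} for $\varphi$ if there are Lipschitz maps $\varphi_k\colon\X\to\R^m$ with
\[
\varphi_k\to\varphi,\qquad(\lip\varphi_k-G)^+\to0\quad\text{in }L^2(\mu).
\]
We say that $\X$ has the \textbf{vector density property} if $|\D_\mu\varphi|$ is admissible for all $\mu$, $m$ and $\varphi$.
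\end{definition}

\begin{lemma}\label{lem:adm}
For any countable family $\mathcal F$ of Lipschitz maps $\X\to\R^m$, the following function is admissible for $\varphi$, as is every larger function in $L^2(\mu)$:
\[
\inf_{\psi\in\mathcal F}\Big(\lip\psi+\sum_{a=1}^m|\D_\mu(\varphi_a-\psi_a)|\Big).
\]
\end{lemma}
\begin{proof}
Each term is admissible, by (S1) applied to the components of $\varphi-\psi$. The admissible functions form a closed subset of $L^2(\mu)$, so it suffices to treat the minimum of two of them. Let $G,G'$ be admissible, with sequences $\varphi_k,\varphi_k'$. If $\chi\colon\X\to[0,1]$ is Lipschitz, then
\[
\lip(\chi\varphi_k+(1-\chi)\varphi'_k)\leq\chi\,\lip\varphi_k+(1-\chi)\lip\varphi_k'+\Lip(\chi)|\varphi_k-\varphi'_k|.
\]
Hence $\chi G+(1-\chi)G'$ is admissible. Let $\chi$ tend in measure to the indicator of $\{G\leq G'\}$.
\end{proof}

\section{Main results}
We begin with the reduction of the dimension of the target.

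\begin{theorem}[Embedding of finite-dimensional sets]\label{thm:red}
Let $K\subseteq\ell_2$ be compact with $\HH^{n+1}(K)=0$.
\begin{itemize}
\item[\rm i)] If $N\geq n$, the length-preserving maps are residual in $\Sh(K;\R^N)$.
\item[\rm ii)] If $N\geq2n+1$, the length-preserving embeddings are residual in $\Sh(K;\R^N)$.
\end{itemize}
\end{theorem}

Both bounds are optimal. The cube $[0,1]^n$ has no length-preserving map to $\R^{n-1}$, since the differential would be isometric almost everywhere. The $n$-skeleton of the $(2n+2)$-simplex has no topological embedding in $\R^{2n}$, by the van Kampen--Flores theorem. The same examples, one dimension higher, show that $\HH^{n+1}(K)<\infty$ is not enough.

Next we turn to abstract spaces.

\begin{theorem}[Identification of the embeddable spaces]\label{thm:char}
Let $\X$ be a compact length space. Then the following conditions are equivalent:
\begin{itemize}
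\item[\rm a)] There is a length-preserving embedding $\X\to\ell_2$.
\item[\rm b)] There is a short embedding $\iota\colon\X\to\ell_2$ for which the conclusion of Lemma \ref{lem:transfer} holds for every $\mu$.
\item[\rm c)] $\X$ is universally infinitesimally Hilbertian and has the vector density property.
\end{itemize}
If in addition $\HH^{n+1}(\X)=0$, then they are also equivalent to:
\begin{itemize}
\item[\rm d)] There is a length-preserving embedding $\X\to\R^{2n+1}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Spaces with curvature bounds]\label{thm:curv}
Let $\X$ be a compact length space that is locally ${\rm CAT}(\kappa)$, or is an Alexandrov space with curvature at least $\kappa$, of any dimension. Then $\X$ satisfies {\rm c)}. Hence $\X$, and every compact subset of it, has a length-preserving embedding in $\ell_2$. Every compact $Y\subseteq\X$ with $\HH^{n+1}(Y)=0$ has a length-preserving embedding in $\R^{2n+1}$ and a length-preserving map to $\R^n$.
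\end{theorem}

The three theorems are proved in Sections \ref{s:red}, \ref{s:char} and \ref{s:curv}. The first one also shows that, in Le Donne's question on bounded length distortion, Euclidean and Hilbert targets are equivalent. We do not address here which spaces have such maps into $\ell_2$.

\begin{corollary}
Let $\X$ be a compact length space with $\HH^{n+1}(\X)=0$. Suppose that a continuous $F\colon\X\to\ell_2$ satisfies $\len(\gamma)\leq\len(F\circ\gamma)\leq C\,\len(\gamma)$ for all curves. Then for every $\eps>0$ some embedding $\X\to\R^{2n+1}$ satisfies the same inequalities with $C+\eps$ in place of $C$.
\end{corollary}
\begin{proof}
Let $(p_i)_{i\geq1}$ be dense in $\X$. The map $j=(2^{-i}\sfd_{p_i})_i\colon\X\to\ell_2$ is short and injective. Then $(F,\eps j)$ is a Lipschitz embedding with the required bounds, and its image is $\HH^{n+1}$-null. Apply Theorem \ref{thm:red} to the image.
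\end{proof}

\subsection{Proof of Theorem \ref{thm:red}}\label{s:red}
We first remove one dimension. In the next lemma, $|U|$ denotes the Lebesgue measure of $U$.

\begin{lemma}[Collapse of a null set]\label{lem:collapse}
Let $K\subseteq\R^k$ be compact with $|K|=0$, and let $\tau>0$. Then there is a short PL map $T\colon\R^k\to\R^k$ with $\|T-\id\|_\infty\leq\tau$ such that $T(K)$ lies in a finite union of hyperplanes.
\end{lemma}
\begin{proof}
We may assume $K\neq\varnothing$. For $h>0$, let $U$ be the open $h$-neighbourhood of $K$, and let $a_1,\dots,a_J$ be the points of $h\mathbb Z^k$ of norm at most $\tau$. As $h\to0$ we have $|U|\to0$ and $Jh^k\to|B(0,\tau)|$. So we can fix $h$ with
\begin{equation}\label{eq:count}
|U|/J<|B(0,h/2)|.
\end{equation}
For $c\in\R^J$ put $\lambda_j(x)=a_j\cdot x+c_j$ and $E_j=\{\lambda_j=\max_i\lambda_i\}$. The function
\[
c\mapsto\int_U\max_i\lambda_i\,\d x-\frac{|U|}{J}\sum_jc_j
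\]
is unchanged if a constant is added to all the $c_j$, and it is coercive on $\{\max_jc_j=0\}$. Its partial derivatives are $|E_j\cap U|-|U|/J$. We let $c$ be a minimiser, so that
\begin{equation}\label{eq:cells}
|E_j\cap U|=|U|/J\quad\text{for every }j.
\end{equation}

Define the convex function $g\coloneqq\max_j(\lambda_j+|a_j|^2/2)$ and its proximal map $T\coloneqq(\id+\partial g)^{-1}$. This map is short, because $\partial g$ is maximal monotone. It is PL, because the graph of $\partial g$ is a finite union of convex polyhedral sets. Also $x-T(x)\in\partial g(T(x))\subseteq\bar B(0,\tau)$.

Let $x\in K$. We claim that the maximum defining $g$ at $y=T(x)$ is attained by at least two indices. This places $y$ in one of finitely many hyperplanes. Suppose instead that it is attained only by $j$. Then $x=y+a_j$, and for $i\neq j$ we have
\[
\lambda_i(x-a_j)+\tfrac12|a_i|^2\leq\lambda_j(x-a_j)+\tfrac12|a_j|^2.
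\]
Rearranging, we get
\[
\lambda_j(x)-\lambda_i(x)\geq\tfrac12|a_i-a_j|^2\geq\tfrac h2|a_i-a_j|.
\]
Thus $\lambda_j\geq\lambda_i$ on $B(x,h/2)$ for every $i$, which gives $B(x,h/2)\subseteq E_j\cap U$. This contradicts \eqref{eq:count} and \eqref{eq:cells}.
\end{proof}

\begin{proposition}[Flattening]\label{prop:flat}
Let $K\subseteq\R^M$ be compact with $\HH^{n+1}(K)=0$, and let $\eps>0$. Then there is a PL map $\Psi\colon\R^M\to\R^M$ with $\Lip(\Psi)\leq1+\eps$ and $\|\Psi-\id\|_\infty\leq\eps$ that sends a neighbourhood of $K$ into a polyhedron of dimension at most $n$.
\end{proposition}
\begin{proof}
Call such a map an $\eps$-flattening of $K$. We prove the statement for all $\eps$ and all $K$ contained in a finite union of affine $k$-planes, by induction on $k$. The case $k=M$ is the proposition. For $k=-1$ the set is empty and we take the identity. Let $k\geq0$.
\smallskip

{\bf Step 1: one plane.}\\
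Assume $K\subseteq\R^k\times\{0\}$. If $k\leq n$, apply $t\mapsto{\rm sgn}(t)(|t|-\tau)^+$ to each of the last $M-k$ coordinates, with $\tau$ small. This is a short PL map that sends a bounded neighbourhood of $K$ into a simplex of $\R^k\times\{0\}$.

If $k>n$, then $K$ is Lebesgue null in $\R^k$. Let $T$ be given by Lemma \ref{lem:collapse} with $\tau=\eps/2$. The set $(T\times\id)(K)$ is compact and $\HH^{n+1}$-null, and it lies in finitely many $(k-1)$-planes. Compose $T\times\id$ with an $\eps/2$-flattening of this set.
\smallskip

{\bf Step 2: several planes.}\\
Let $K\subseteq V_1\cup\dots\cup V_r$ with distinct $k$-planes $V_i$, and let $S$ be the union of their pairwise intersections. By induction $K\cap S$ has an $\eps/2$-flattening $\Phi$. It sends an open set $O\supseteq K\cap S$ into a polyhedron of dimension at most $n$. Choose an open $O'\supseteq K\cap S$ whose closure is a compact subset of $O$. The sets $K_i=(K\setminus O')\cap V_i$ are compact and pairwise disjoint. Take smooth functions $\chi_i\colon\R^M\to[0,1]$ with disjoint compact supports and $\chi_i=1$ near $K_i$.

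Given $\tau>0$, Step 1 provides $\tau$-flattenings $T_i$ of $K_i$. Set
\[
R_0\coloneqq\id+\sum_i\chi_i\,(T_i-\id).
\]
On the support of $\chi_i$, the differential of $R_0$ is $(1-\chi_i)I+\chi_i\,\d T_i+(T_i-\id)\otimes\d\chi_i$. Hence $\|\d R_0\|\leq1+C\tau$ a.e., where $C$ does not depend on $\tau$.

Triangulate a cube containing the supports of the $\chi_i$ in its interior, in such a way that all the $T_i$ are affine on each simplex. Then $R_0$ is smooth on each simplex. Its affine interpolations on finer and finer subdivisions with simplices of uniformly bounded shape converge to it, together with their differentials \cite[Section 9]{Mun}. Let $R$ be a fine enough interpolation, extended by the identity outside the cube. Then $R$ is PL and satisfies
\[
\Lip(R)\leq1+(C+1)\tau,\qquad\|R-\id\|_\infty\leq\tau,\qquad R=T_i\text{ near }K_i.
\]
For small $\tau$ we have $R(O')\subseteq O$, and $\Psi\coloneqq\Phi\circ R$ obeys the two required bounds. It maps $O'$ into $\Phi(O)$. It maps a neighbourhood of $K_i$ into the image under the PL map $\Phi$ of a polyhedron of dimension at most $n$. These open sets cover $K$, so $\Psi$ is an $\eps$-flattening.
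\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:red}]
Let $\mathcal U_\eps$ be the set of $G\in\Sh(K;\R^N)$ such that $\len(G\circ\gamma)\geq|\gamma_1-\gamma_0|-\eps$ for all curves $\gamma$ in $K$. By Baire's theorem and \eqref{eq:lp}, it suffices to show that $\mathcal U_\eps$ has dense interior, and that $\mathcal I_\eps$ is dense if $N\geq2n+1$.

Fix $F\in\Sh(K;\R^N)$, and extend it to a short map on $\ell_2$ by Kirszbraun's theorem. Let $\eta\in(0,1)$. Choose a coordinate projection $\Pi\colon\ell_2\to\R^M$ that moves the points of $K$ by at most $\eta$. Let $\Psi$ be an $\eta$-flattening of $\Pi(K)$. There is $r\in(0,1)$ such that $\Psi$ sends the $r$-neighbourhood of $\Pi(K)$ into a polyhedron $P$ of dimension at most $n$.

By Theorem \ref{thm:KA}, there are a triangulation of $P$ and a map $h\colon P\to\R^N$, affine on each simplex, with $|h-F|\leq\eta r/2$ on $P$ and
\begin{equation}\label{eq:h}
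(1-\eta)|u-v|\leq|h(u)-h(v)|\leq(1+\eta)|u-v|\quad\text{for }u,v\text{ in a common simplex.}
\end{equation}
If $N\geq2n+1$, we can also make $h$ injective. Indeed, we start from an isometric folding and move the images of the vertices slightly into general position. Define
\[
u\coloneqq\Psi\circ\Pi,\qquad F'\coloneqq(1+\eta)^{-2}\,h\circ u\quad\text{on }K.
\]
We check that $F'$ is short. If $|\Pi x-\Pi y|<r$, then $\Psi$ maps the segment $[\Pi x,\Pi y]$ to a polygonal curve in $P$. So \eqref{eq:h} gives $|h(u(x))-h(u(y))|\leq(1+\eta)^2|x-y|$. Otherwise $|x-y|\geq r$, and
\[
|h(u(x))-h(u(y))|\leq(1+\eta)|x-y|+\eta r\leq(1+\eta)^2|x-y|.
\]
Since $|u(x)-x|\leq2\eta$ on $K$, we have $F'\to F$ uniformly as $\eta\to0$.

Apply Lemma \ref{lem:stable} to $F'$, to $\psi=(1-\eta)(1+\eta)^{-2}u$, and to the preimages under $u$ of the simplices of $P$. For small $\eta$ we have $|\psi(x)-x|\leq\eps/4$ on $K$, and the lemma shows that $F'$ is an interior point of $\mathcal U_\eps$. Finally, if $h$ is injective, then $F'(x)=F'(y)$ implies $|x-y|\leq4\eta$. Thus $F'\in\mathcal I_\eps$ for small $\eta$.
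\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}\label{s:char}
For $b\in\R^m$ with $|b|<1$, consider the following quadratic forms on $\R^m\times\R$:
\begin{equation}\label{eq:Q}
\Gamma_b(\theta,t)\coloneqq|\theta|^2+2t\,\theta\cdot b+t^2,\qquad
Q_b(v,w)\coloneqq|v|^2+\frac{(w-b\cdot v)^2}{1-|b|^2}.
\end{equation}
Their matrices are inverse to each other, so $Q_b(\zeta)=\sup_\xi\big(2\xi\cdot\zeta-\Gamma_b(\xi)\big)$. It follows that $Q_b(\zeta)$ is jointly convex in $(b,\zeta)$ and that $Q_b(v,w)\geq w^2$.

The next result converts information valid almost everywhere for each measure into a bound valid at every point.

\begin{proposition}\label{prop:minimax}
Let $\X$ be a compact length space satisfying {\rm c)}. Let $F\colon\X\to\R^m$ and $f\colon\X\to\R$ be $L$-Lipschitz, where $0<L<1$. Put $\varphi=(F,f)$ and let $\eps>0$. Then there are a Lipschitz map $\tilde\varphi$ with $|\tilde\varphi-\varphi|<\eps$ and a continuous $b\colon\X\to\R^m$ with $|b|<1$ such that
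\[
e(x)\coloneqq\limsup_{y,z\to x}\frac{Q_{b(x)}(\tilde\varphi(y)-\tilde\varphi(z))}{\sfd(y,z)^2}<1\quad\text{for every }x\in\X.
\]
\end{proposition}
\begin{proof}
The pairs $(b,\tilde\varphi)$, with $b$ continuous, $|b|<1$ and $\tilde\varphi$ Lipschitz, form a convex set. The functions $e-1$ and $|\tilde\varphi-\varphi|^2-\eps^2$ are bounded, upper semicontinuous in $x$, and convex in $(b,\tilde\varphi)$. We apply Fan's minimax theorem \cite{Fan} on the compact convex set of probability measures on two disjoint copies of $\X$. It then suffices to find, for given measures $\sigma,\rho$ on $\X$ with $\sigma(\X)+\rho(\X)=1$, a pair such that
\begin{equation}\label{eq:dual}
\int(e-1)\,\d\sigma+\int(|\tilde\varphi-\varphi|^2-\eps^2)\,\d\rho<0.
\end{equation}

Let $\mu=\sigma+\rho$ and define $\beta_a=\langle\nabla F_a,\nabla f\rangle$ with respect to $\mu$. Then $|\beta|\leq L^2$. By (S2), for every $(\theta,t)$ we have $\mu$-a.e.
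\[
|\D_\mu(\theta\cdot F+tf)|^2\leq L^2|\theta|^2+2t\,\theta\cdot\beta+L^2t^2\leq L\,\Gamma_{\beta/L}(\theta,t).
\]
Fix $L<\kappa_1<\kappa_2<1$. The forms $\Gamma_b$ with $|b|\leq L$ are uniformly positive. So there are a finite Borel partition $(A_j)$ of $\X$ and vectors $b_j$ with $|b_j|\leq L$ such that $L\Gamma_{\beta/L}\leq\kappa_1\Gamma_{b_j}$ a.e.\ on $A_j$. Let $S_j$ be the inverse square root of the matrix of $\Gamma_{b_j}$. Then $Q_{b_j}(\zeta)=|S_j\zeta|^2$, and the bounded function $|\D_\mu(S_j\varphi)|^2$ is at most $\kappa_1$ a.e.\ on $A_j$. Approximating the indicators of the $A_j$, we find a Lipschitz partition of unity $(\chi_j)$ with
\[
\sum_j\int\chi_j\,|\D_\mu(S_j\varphi)|^2\,\d\sigma\leq\kappa_2\,\sigma(\X).
\]
By the vector density property there are Lipschitz maps $\varphi^j_k$ such that, as $k\to\infty$,
\[
\varphi^j_k\to\varphi,\qquad\big(\lip(S_j\varphi_k^j)-|\D_\mu(S_j\varphi)|\big)^+\to0\quad\text{in }L^2(\mu).
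\]
Put $b=\sum_j\chi_jb_j$ and $\tilde\varphi_k=\sum_j\chi_j\varphi^j_k$. Since $\sum_j\chi_j=1$, we can write
\[
\tilde\varphi_k(y)-\tilde\varphi_k(z)=\sum_j\chi_j(y)\big(\varphi^j_k(y)-\varphi^j_k(z)\big)+\sum_j\big(\chi_j(y)-\chi_j(z)\big)(\varphi^j_k-\varphi)(z).
\]
By the joint convexity of $Q$, the function $e_k$ associated with $(b,\tilde\varphi_k)$ satisfies
\[
\sqrt{e_k}\leq\Big(\sum_j\chi_j\,\lip(S_j\varphi^j_k)^2\Big)^{1/2}+C\sum_j|\varphi_k^j-\varphi|,
\]
with $C$ independent of $k$. Therefore the upper limit of the left side of \eqref{eq:dual} is at most $(\kappa_2-1)\sigma(\X)-\eps^2\rho(\X)$, which is negative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char}]
Lemma \ref{lem:transfer} gives ${\rm a)}\Rightarrow{\rm b)}$, and ${\rm d)}\Rightarrow{\rm a)}$ is trivial. If $\HH^{n+1}(\X)=0$, the image of a short embedding is $\HH^{n+1}$-null, so ${\rm a)}\Rightarrow{\rm d)}$ follows from Theorem \ref{thm:red}.
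\smallskip

{\bf Step 1: proof of ${\rm b)}\Rightarrow{\rm c)}$.}\\
Fix $\mu$ and let $\nu=\iota_\#\mu$. By (S4), $W^{1,2}(\X,\mu)$ is Hilbert. Let $\varphi\colon\X\to\R^m$ be Lipschitz. The components of $\varphi\circ\iota^{-1}$ belong to $W^{1,2}(\ell_2,\nu)$. Let $B$ be the field of operators $\ell_2\to\R^m$ whose rows are their gradients. Then $\|B\|\circ\iota=|\D_\mu\varphi|$. By (S4) and the observation following it, there are Lipschitz maps $\psi_k$ of class $C^1$ with $\psi_k\to\varphi\circ\iota^{-1}$ and $\d\psi_k\to B$ in $L^2(\nu)$. As $\iota$ is short, $\lip(\psi_k\circ\iota)\leq\|\d\psi_k\|\circ\iota$. Thus $|\D_\mu\varphi|$ is admissible.
\smallskip

{\bf Step 2: the twist.}\\
Assume c). Let $F,f,\eps$ and $\tilde\varphi=(\tilde F,\tilde f)$ be as in Proposition \ref{prop:minimax}, with $\eps<1$. We write $\Delta g=g(x)-g(y)$ for increments. Since $e$ attains its maximum, there are $\kappa<1$, a finite open cover $(U_j)_{j\leq J}$ of $\X$, and vectors $|b_j|<1$ such that
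\[
Q_{b_j}(\Delta\tilde\varphi)\leq\kappa\,\sfd(x,y)^2\quad\text{for }x,y\in U_j.
\]
Choose Lipschitz $\chi_j\geq0$ supported in $U_j$ with $\sum_j\chi_j^2=1$. For $\lambda\in(0,\eps)$ define
\[
g_j\coloneqq\frac{\tilde f-b_j\cdot\tilde F}{\sqrt{1-|b_j|^2}},\qquad z_j\coloneqq\lambda\chi_j\exp({\rm i}g_j/\lambda),\qquad F'\coloneqq(\tilde F,z_1,\dots,z_J).
\]
Thus $F'$ takes values in $\R^m\times\mathbb C^J\subseteq\ell_2$, and $|F'-(F,0)|\leq2\eps$. With $s_j=\chi_j(x)\chi_j(y)$, we have
\[
|\Delta F'|^2=|\Delta\tilde F|^2+\sum_js_j\Big(2\lambda\sin\frac{\Delta g_j}{2\lambda}\Big)^2+\lambda^2\sum_j(\Delta\chi_j)^2.
\]
Moreover $|\Delta\tilde F|^2+(\Delta g_j)^2=Q_{b_j}(\Delta\tilde\varphi)$ and $\sum_js_j=1-\frac12\sum_j(\Delta\chi_j)^2$.

For $x,y$ in a common $U_j$ we also have $|\Delta\tilde F|^2\leq\kappa\,\sfd(x,y)^2$. Hence, for all close enough $x,y$,
\[
|\Delta F'|^2\leq\Big(\kappa+\lambda^2\sum_j\Lip(\chi_j)^2\Big)\sfd(x,y)^2.
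\]
Fix $\lambda$ so that the constant is at most $1$. As $\X$ is a length space, $F'$ is short. On the other hand, there is $\delta>0$ such that $\sfd(x,y)\leq\delta$ implies
\begin{equation}\label{eq:dom}
|\Delta F'|^2\geq(1-\eps)\sum_js_j\,Q_{b_j}(\Delta\tilde\varphi)\geq(1-\eps)^2(\Delta\tilde f)^2.
\end{equation}

{\bf Step 3: proof of ${\rm c)}\Rightarrow{\rm a)}$.}\\
For $p\in\X$ and $\eta>0$, let $\mathcal U_{p,\eta}$ consist of the maps $G\in\Sh(\X;\ell_2)$ such that $\len(G\circ\gamma)\geq|\sfd_p(\gamma_1)-\sfd_p(\gamma_0)|-\eta$ for all curves. Any short map is a uniform limit of $L$-Lipschitz maps $F\colon\X\to\R^m$ with $L<1$, and we may take $L$ as close to $1$ as we wish. Apply Step 2 to such an $F$ and to $f=L\sfd_p$. Then use \eqref{eq:dom} and Lemma \ref{lem:stable}, with $\psi=(1-\eps)\tilde f$ and a finite closed cover by sets of diameter at most $\delta$. If $1-L$ and $\eps$ are small, $F'$ is an interior point of $\mathcal U_{p,\eta}$. So this set has dense interior.

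The sets $\mathcal I_\eta$ are dense too, since we can append to $F$ a small multiple of a short injective map. Let $p$ range in a countable dense set and let $\eta=1/k$. Baire's theorem yields an injective short map satisfying \eqref{eq:lp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:curv}}\label{s:curv}
We use standard facts of comparison geometry from \cite{AKP,BBI}. We denote by $\tilde\angle_z(p,q)$ the comparison angle at $z$ in the model plane of curvature $\kappa$.

\begin{proof}[Proof of Theorem \ref{thm:curv}]
The statements on embeddings follow from c) and Theorems \ref{thm:char} and \ref{thm:red}. The space $\X$ is universally infinitesimally Hilbertian by \cite{DGPS} in the first case and by \cite[Corollary 1.4]{NPS} in the second. It remains to prove the vector density property.

Fix $\mu$ and a Lipschitz map $\varphi\colon\X\to\R^m$. Let $Z\subseteq\X$ be countable and dense, and let $\mathcal V$ be the rational span of the $\varphi_a$ and of the $\sfd_p$ with $p\in Z$. By (S2), for $\mu$-a.e.\ $x$ the form $\langle\nabla f,\nabla g\rangle(x)$ on $\mathcal V$ defines a real Hilbert space $H_x$. We write $\nabla f\in H_x$ for the class of $f$. We have $|\nabla\sfd_p|\leq1$ and $|\D_\mu\varphi|(x)=\max_{|\xi|=1}|\sum_a\xi_a\nabla\varphi_a|$.
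\smallskip

{\bf Step 1: velocities.}\\
For an absolutely continuous curve $\gamma$, for a.e.\ $t$ and every $r>0$, we have
\begin{equation}\label{eq:speed}
|\dot\gamma_t|=\sup_{p\in Z\cap B(\gamma_t,r)}(\sfd_p\circ\gamma)'_t=\sup_{p\in Z\cap B(\gamma_t,r)}-(\sfd_p\circ\gamma)'_t.
\end{equation}
Indeed, on a short interval the integral of each supremum bounds the distance between the endpoints, as one sees by taking $p$ close to one of them.

Call $v\in H_x$ a \emph{velocity} if $|v|\leq1$ and there is $(\gamma,t)$ satisfying \eqref{eq:speed}, with $\gamma_t=x$, $|\dot\gamma_t|>0$ and
\[
(f\circ\gamma)'_t=|\dot\gamma_t|\langle v,\nabla f\rangle\quad\text{for all }f\in\mathcal V.
\]
The set of velocities is symmetric, by time reversal. By (S3) and the countability of $\mathcal V$, for $\mu$-a.e.\ $x$ we have $|\nabla f|=\sup_v\langle v,\nabla f\rangle$ for all $f\in\mathcal V$ with $\nabla f\neq0$. Fix such an $x$, and $r>0$ small enough for the comparison inequalities to hold in $B(x,10r)$.

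Every unit vector $\theta\in H_x$ is then a limit of velocities. By \eqref{eq:speed}, it is also a limit of vectors $\nabla\sfd_p$ with $p\in Z\cap B(x,r)$ and $p\neq x$.
\smallskip

{\bf Step 2: differences of distance functions.}\\
Let $\theta,\theta'\in H_x$ be unit vectors at angle $\alpha$, and let $p,q$ be as above, with $|\nabla\sfd_p-\theta|\leq\eps$ and $|\nabla\sfd_q-\theta'|\leq\eps$, where $\eps<1$. We claim that, for an absolute constant $C$,
\begin{equation}\label{eq:diff}
\lip(\sfd_p-\sfd_q)(x)\leq|\theta-\theta'|+C\sqrt\eps.
\end{equation}
Take a velocity $v$ with $|v-\theta|\leq\eps$, given by $(\gamma,t)$, and put $y^\pm=\gamma_{t\pm s}$. As $s\downarrow0$ we have $\cos\tilde\angle_x(p,y^\pm)\to\mp\langle v,\nabla\sfd_p\rangle$, and likewise for $q$. Fix $s$ small. Up to errors $O(\sqrt\eps)$, at $z=x$ we have
\[
\tilde\angle_z(p,y^-)=0,\quad\tilde\angle_z(q,y^-)=\alpha,\quad\tilde\angle_z(p,y^+)=\pi,\quad\tilde\angle_z(q,y^+)=\pi-\alpha.
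\]
By continuity the same holds for all $z$ in a neighbourhood $U$ of $x$.

Let $\omega$ be the angle between any two geodesics from $z\in U$ to $p$ and to $q$. Under an upper curvature bound, angles do not exceed comparison angles, so
\[
\omega\leq\tilde\angle_z(p,y^-)+\tilde\angle_z(q,y^-).
\]
Under a lower bound, angles are not smaller than comparison angles, and the three angles between three geodesics from $z$ add up to at most $2\pi$. So
\[
\omega\leq2\pi-\tilde\angle_z(p,y^+)-\tilde\angle_z(q,y^+).
\]
In both cases $\omega\leq\alpha+O(\sqrt\eps)$.

By the first variation formula, the right derivative of $\sfd_p$ along a unit-speed geodesic in $U$ is minus the cosine of the least angle that it makes with a geodesic to $p$. The least angles for $p$ and for $q$ differ by at most $\alpha+O(\sqrt\eps)$. Hence the derivative of $\sfd_p-\sfd_q$ is bounded in absolute value by $2\sin(\alpha/2)+O(\sqrt\eps)$. This proves \eqref{eq:diff}.
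\smallskip

{\bf Step 3: averaging.}\\
Let $W\subseteq H_x$ be the span of the $\nabla\varphi_a$, and suppose that $k=\dim W\geq1$. Let $\d\theta$ be the uniform probability on its unit sphere. By Step 1 there is a finitely valued Borel map $\theta\mapsto p(\theta)$ with $|\nabla\sfd_{p(\theta)}-\theta|\leq\eps$. For $w\in W$ set
\[
u_w\coloneqq k\int\langle w,\theta\rangle\,\sfd_{p(\theta)}\,\d\theta.
\]
This is a finite real combination of distance functions. It is linear in $w$, and $|\nabla u_w-w|\leq k\eps|w|$. If $|w|=1$, let $\theta'=\theta-2\langle w,\theta\rangle w$ be the reflection of $\theta$. Then
\[
u_w=\frac k2\int\langle w,\theta\rangle\,(\sfd_{p(\theta)}-\sfd_{p(\theta')})\,\d\theta,
\]
so \eqref{eq:diff} yields
\[
\lip u_w(x)\leq k\int\langle w,\theta\rangle^2\,\d\theta+Ck\sqrt\eps=1+Ck\sqrt\eps.
\]
Define $\psi_a=u_{\nabla\varphi_a}$. Then
\[
\lip\psi(x)=\sup_{|\xi|=1}\lip(\xi\cdot\psi)(x)\leq(1+Ck\sqrt\eps)|\D_\mu\varphi|(x),\qquad|\nabla\psi_a-\nabla\varphi_a|\leq k\eps|\nabla\varphi_a|.
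\]
If $W=\{0\}$, we take $\psi=0$. Now approximate the coefficients of $\psi$ by rational numbers and let $\eps\to0$. We see that the infimum in Lemma \ref{lem:adm}, for $\mathcal F=\mathcal V^m$, is at most $|\D_\mu\varphi|$ at $\mu$-a.e.\ point. Hence $|\D_\mu\varphi|$ is admissible.
\end{proof}

\section{Consequences for the metric vector calculus}
We return to the question of the introduction. A single map transports the concrete calculus of \cite{PR} to $\X$, for all measures and all exponents at once.

\begin{theorem}[Cotangent module]
Let $\HH^{n+1}(\X)=0$. Assume that $\X$ is a compact subset of $\ell_2$, or of a compact length space satisfying {\rm c)}. Then there is a short embedding $\iota\colon\X\to\R^{2n+1}$ with the following properties, for every measure $\mu$ and all conjugate $p,q\in(1,\infty)$. Put $\nu=\iota_\#\mu$.
\begin{itemize}
\item[\rm i)] Composition with $\iota$ identifies $W^{1,p}(\R^{2n+1},\nu)$ with $W^{1,p}(\X,\mu)$ and preserves minimal weak upper gradients.
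\item[\rm ii)] The cotangent module of $(\X,\mu)$ is the dual of the space of $L^q$-sections of the $q$-tangent bundle $T_\nu\R^{2n+1}$.
\item[\rm iii)] This bundle is the least one that contains $(\iota\circ\gamma)'_t$ at the point $\iota(\gamma_t)$, for a.e.\ $(\gamma,t)$ and every $q$-test plan on $(\X,\mu)$.
\end{itemize}
\end{theorem}
\begin{proof}
Theorems \ref{thm:char} and \ref{thm:red} provide a short length-preserving embedding. Lemma \ref{lem:transfer} gives i), and its proof identifies the test plans. The cotangent module is determined by the Sobolev functions and their minimal weak upper gradients. So ii) and iii) follow from \cite[Theorems 4.1 and 3.3]{PR}.
\end{proof}

Finally, the vector density property cannot be dropped from Theorem \ref{thm:char}.

\begin{remark}[Hilbertianity alone is not enough]{\rm
In each dyadic subsquare of $[0,1]^2$, of side $s$, choose an equilateral triangle of side $s/2$. Join its vertices to a new point by three segments of length $s/4$. The resulting length space $\X$ is compact, has Hausdorff dimension $2$, and contains the square isometrically.

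Realise $\X$ in $\ell_2$ by placing each new point at height $s$ above the centroid of its triangle, along a new coordinate direction. This is a bi-Lipschitz map. It preserves the speed of a curve at almost every time spent in the square, and multiplies it by a fixed constant on the segments. So, for any measure, it multiplies all minimal weak upper gradients by the same function. The pointwise parallelogram identity is preserved, and $\X$ is universally infinitesimally Hilbertian.

Suppose that $F\colon\X\to\ell_2$ is length-preserving. It is short, and its restriction to the square has an isometric differential at almost every point. At such a point, the vertices of the triangles in the dyadic squares containing it are sent to triples of circumradius $(1+o(1))s/(2\sqrt3)$. For small $s$ these nearly equilateral triples fit in no ball of radius $s/4$, which is a contradiction.
\fr}\end{remark}

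\small
\begin{thebibliography}{99}
\bibitem{Ako} A.~Akopyan, \emph{PL-analogue of Nash--Kuiper theorem}, preprint, 2007 (in Russian).
\bibitem{AKP} S.~Alexander, V.~Kapovitch, A.~Petrunin, \emph{Alexandrov geometry: foundations}, Amer. Math. Soc., 2024.
\bibitem{AGS13} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. 29 (2013).
\bibitem{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below}, Invent. Math. 195 (2014).
\bibitem{AHA} F.~Aurenhammer, F.~Hoffmann, B.~Aronov, \emph{Minkowski-type theorems and least-squares clustering}, Algorithmica 20 (1998).
\bibitem{Bate} D.~Bate, \emph{Purely unrectifiable metric spaces and perturbations of Lipschitz functions}, Acta Math. 224 (2020).
\bibitem{BBI} D.~Burago, Yu.~Burago, S.~Ivanov, \emph{A course in metric geometry}, Amer. Math. Soc., 2001.
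\bibitem{Che} J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).
\bibitem{DGPS} S.~Di Marino, N.~Gigli, E.~Pasqualetto, E.~Soultanis, \emph{Infinitesimal Hilbertianity of locally ${\rm CAT}(\kappa)$-spaces}, J. Geom. Anal. 31 (2021).
\bibitem{EBS} S.~Eriksson-Bique, E.~Soultanis, \emph{Curvewise characterizations of minimal upper gradients and the construction of a Sobolev differential}, Anal. PDE 17 (2024); arXiv:2102.08097.
\bibitem{Fan} K.~Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. U.S.A. 39 (1953).
\bibitem{FF} H.~Federer, W.~H.~Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
\bibitem{Gig15} N.~Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
\bibitem{Gig18} N.~Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
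\bibitem{Gro} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.
\bibitem{KSS} B.~Kirchheim, E.~Spadaro, L.~Sz\'ekelyhidi Jr., \emph{Equidimensional isometric maps}, Comment. Math. Helv. 90 (2015).
\bibitem{Krat} S.~Krat, \emph{Approximation problems in length geometry}, Ph.D. thesis, Pennsylvania State University.
\bibitem{LP} U.~Lang, C.~Plaut, \emph{Bilipschitz embeddings of metric spaces into space forms}, Geom. Dedicata 87 (2001).
\bibitem{LD} E.~Le Donne, \emph{Lipschitz and path isometric embeddings of metric spaces}, Geom. Dedicata 166 (2013).
\bibitem{Min1} B.~Minemyer, \emph{Isometric embeddings of polyhedra into Euclidean space}, J. Topol. Anal. 7 (2015).
\bibitem{Min2} B.~Minemyer, \emph{Isometric embeddings of pro-Euclidean spaces}, Anal. Geom. Metr. Spaces 3 (2015).
\bibitem{Mun} J.~R.~Munkres, \emph{Elementary differential topology}, Princeton Univ. Press, 1966.
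\bibitem{Nash} J.~Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954).
\bibitem{NPS} J.~N\'u\~nez-Zimbr\'on, E.~Pasqualetto, E.~Soultanis, \emph{Spaces with Riemannian curvature bounds are universally infinitesimally Hilbertian}, arXiv:2508.05483.
\bibitem{OAI} OpenAI, \emph{A doubling Hilbert subset with no finite-dimensional bi-Lipschitz embedding}, preprint, 2026, github.com/openai/math.
\bibitem{PR} E.~Pasqualetto, T.~Rajala, \emph{Vector calculus on weighted reflexive Banach spaces}, arXiv:2306.03684.
\bibitem{Pet} A.~Petrunin, \emph{Intrinsic isometries in Euclidean space}, St. Petersburg Math. J. 22 (2011).
\end{thebibliography}

\end{document}
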